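\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks

\title{\bf Uniqueness of Weak Solutions with Bounded Density to Compressible Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the barotropic compressible Navier--Stokes equations on the torus or the whole space of two or three dimensions. The pressure and the bulk viscosity are general locally Lipschitz functions of the density. We prove that weak solutions whose density is merely bounded, and may vanish, are unique and depend H\"older continuously on the data, provided the velocity belongs to $L^q(0,T;H^1)$, with $q>2$ in two dimensions and $q>4$ in three. If the initial velocity is in $H^1$, the endpoint values of $q$ are allowed; in two dimensions, uniqueness then holds among all finite energy weak solutions with bounded density. The earlier results known to us require either a linear pressure law or additional regularity of the density. As an application, the Vaigant--Kazhikhov system with $\beta>4/3$ is globally well posed for large data with discontinuous density and vacuum.
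\end{abstract}

\section{Introduction}\label{sec1}

The motion of a viscous barotropic fluid is governed by the system
\begin{align}
&\rho_t+\dv(\rho u)=0,\label{1.1}\\
&(\rho u)_t+\dv(\rho u\otimes u)-\mu\Delta u-\nabla\big((\mu+\lambda(\rho))\dv u\big)+\nabla P(\rho)=0,\label{1.2}\\
&(\rho,\rho u)|_{t=0}=(\rho_0,m_0)\label{1.3}
\end{align}
in $\Omega\times(0,T)$, where $\Omega$ is $\T^N=\R^N/\mathbb Z^N$ or $\R^N$, $N=2,3$, and $T<\infty$. The unknowns are the density $\rho\geq0$ and the velocity $u$. On $\R^N$ the density at infinity is a constant $\tilde\rho>0$. On the pressure $P$ and the viscosities we assume only that
\begin{equation}\label{1.4}
\begin{gathered}
\mu>0\text{ is constant},\qquad P,\lambda\text{ are locally Lipschitz on }[0,\infty),\\
\nu:=2\mu+\lambda>0\text{ on }[0,\infty).
\end{gathered}
\end{equation}
This covers the law $P=\rho^\gamma$, $\gamma\geq1$, with constant viscosities, and the Vaigant--Kazhikhov law $\lambda=\rho^\beta$, $\beta\geq1$. The pressure need not be monotone.

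Global weak solutions of finite energy were constructed by Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. Between these and the strong solutions lies a class in which the density is bounded but has no further regularity, so that interfaces and pockets of vacuum are admitted. Hoff \cite{Hoff95} obtained global solutions of this kind for data of small energy; see also \cite{Hoff02,HS}. Desjardins \cite{Des} obtained local ones for all $\rho_0\in L^\infty(\T^N)$ and $u_0\in H^1(\T^N)$, and Danchin--Mucha \cite{DM23} obtained global ones when the bulk viscosity is large. For $\lambda=\rho^\beta$ on $\T^2$, following Vaigant--Kazhikhov \cite{VK}, Huang--Li \cite{HL} proved global existence for all such data if $\beta>4/3$. For strong solutions the range has recently been enlarged to $\beta>1$ by Fan--Jiang--Li--L\"u \cite{FJLL}, and to $\beta=1$ by Fan--Huang--Lei \cite{FHL} and Li--Liang--Ye \cite{LLY}.

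Much less is known about uniqueness in this class. The weak-strong uniqueness theorems of Germain \cite{Ger} and Feireisl--Jin--Novotn\'y \cite{FJN} need an integrable gradient of one of the two densities. Hoff \cite{Hoff06} compared solutions with discontinuous densities, assuming that $\nabla u\in L^1(0,T;L^\infty)$ and that either $P$ is linear or the difference quotient $(P(\rho_1)-P(\rho_2))/(\rho_1-\rho_2)$ has an integrable gradient. Danchin--Fanelli--Paicu \cite{DFP} treated general pressures when the density has tangential regularity. The result closest to ours is that of Danchin--Mucha \cite{DM23}. They allow an arbitrary bounded density with vacuum, and prove uniqueness for constant viscosities and a linear pressure law. To our knowledge, uniqueness for a merely bounded density has remained open for $P=\rho^\gamma$ with $\gamma>1$, and also for $\lambda=\rho^\beta$. This is in contrast with inhomogeneous incompressible flows, for which we refer to \cite{DM19,HSWZ}.

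The purpose of this paper is to solve this problem. We write $\|\cdot\|_l$ for the norm of $L^l(\Omega)$ and $H^{-1}$ for the dual of $H^1=H^1(\Omega)$, and we set
$$
\kappa=2\quad\text{if }N=2,\qquad\kappa=4\quad\text{if }N=3.
$$

\begin{definition}
Let $\kappa\leq q<\infty$, $0\leq\rho_0\in L^\infty$ and $m_0\in L^2$. On $\T^N$ suppose that $\int\rho_0dx>0$, and put $\tilde\rho=1$. A pair $(\rho,u)$ is a \emph{weak solution of class $\cW_q$} if
$$
0\leq\rho\in L^\infty(\Omega\times(0,T)),\qquad\rho-\tilde\rho\in L^\infty(0,T;L^2),\qquad u\in L^q(0,T;H^1),
$$
and (\ref{1.1})--(\ref{1.3}) hold against test functions in $C_c^\infty(\Omega\times[0,T))$. It is \emph{bounded by $K$} if these three norms are at most $K$ and, on $\T^N$, also $\int\rho_0dx\geq1/K$.
\end{definition}

No energy inequality is required. Our main results are the following.

\begin{theorem}\label{thm1}
Assume (\ref{1.4}) and let $q>\kappa$. Then (\ref{1.1})--(\ref{1.3}) has at most one weak solution of class $\cW_q$.

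Moreover, let $(\rho_i,u_i)$, $i=1,2$, be weak solutions of class $\cW_q$, bounded by $K$, whose data satisfy
$$
\|\rho_{01}-\rho_{02}\|_2+\|m_{01}-m_{02}\|_2\leq\ep\leq1 .
$$
Then, for every function $\Phi$ with Lipschitz constant at most one,
\begin{equation}\label{1.5}
\sup_{0\leq t\leq T}\|\Phi(\rho_1)-\Phi(\rho_2)\|_{H^{-1}}+\|\sqrt{\rho_1}(u_1-u_2)\|_{L^2(0,T;L^2)}\leq C\ep^\alpha,
\end{equation}
where $C$ and $\alpha>0$ depend only on $K,T,q,\Omega,\tilde\rho,\mu,\lambda$ and $P$.
\end{theorem}

\begin{theorem}\label{thm2}
Assume (\ref{1.4}) and let $m_0=\rho_0u_0$ with $u_0\in H^1$. Then every weak solution of class $\cW_\kappa$ satisfies $u\in L^\infty(0,T;H^1)$, and there is at most one such solution. In particular, if $N=2$, there is at most one weak solution with
$$
\rho\in L^\infty(\Omega\times(0,T)),\qquad\rho-\tilde\rho,\ \sqrt\rho u\in L^\infty(0,T;L^2),\qquad\nabla u\in L^2(0,T;L^2).
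$$
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega=\T^2$, $P=\rho^\gamma$ and $\lambda=\rho^\beta$, with $\gamma>1$ and $\beta>4/3$. Let $0\leq\rho_0\in L^\infty$, $\rho_0\not\equiv0$, $u_0\in H^1$ and $m_0=\rho_0u_0$. Then (\ref{1.1})--(\ref{1.3}) has exactly one global weak solution which is of class $\cW_2$ on every finite time interval.
\end{corollary}

\begin{remark}
The solutions in \cite{Des,DM23} have bounded density and $u\in L^\infty(0,T;H^1)$, so they are unique. The solutions in \cite{Hoff02,HS} with $u_0\in H^s$ satisfy $\|u(t)\|_{H^1}\leq Ct^{-(1-s)/2}$, so they are unique whenever $s>N/2-1$, which is the whole subcritical range. The choices $\Phi(\rho)=\rho$ and $\Phi(\rho)=\rho^2/(2K)$ on $[0,K]$ show that the density also depends continuously on the data in the strong topology of $L^2_{loc}$. We make no claim about unbounded densities, domains with boundary, or variable shear viscosity.
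\end{remark}

Let us explain the proof. It has some features in common with the work of Li \cite{Li} on nematic liquid crystal flows with vacuum. There, two levels of energy estimates are carried out without a lower bound of the density. In two dimensions they are closed with the logarithmic inequality of Huang--Wang \cite{HW}: since the logarithm has a small coefficient, Gronwall's inequality turns it into a harmless power. We estimate the difference of two solutions and the solution of the adjoint problem. The logarithm now comes from the velocity being only log-Lipschitz, as in Yudovich \cite{Yud}. The small coefficient is obtained by subdividing the time interval, and the power that is lost determines $\alpha$.

The main obstacle is that $\rho_1-\rho_2$ can be estimated only in $H^{-1}$, which says nothing about $P(\rho_1)-P(\rho_2)$ unless $P$ is linear. To estimate nonlinear functions of the density, we compare both the positions of the particles and their compressions. The compression of a particle is determined by the time integral, along its path, of the effective viscous flux
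$$
F=\nu(\rho)\dv u-P(\rho).
$$
The difference $F_1-F_2$ contains one more derivative of $u_1-u_2$ than we control. Our key observation is that its \emph{integral along the paths} can nevertheless be estimated by duality. This integral is the pairing of $F_1-F_2$ with a solution $\Pi$ of the continuity equation. Although $\Pi$ is rough, it can be inserted in the adjoint problem as an artificial pressure, and the effective flux of that problem still belongs to $L^2(0,T;H^1)$; see Lemma \ref{lem3.2}. The same flux takes care of the discontinuous coefficient $\nu(\rho)$.

Several other ingredients are borrowed. The estimates by the effective flux and the material derivative are due to Hoff \cite{Hoff95}. The comparison of densities in $H^{-1}$ and of velocities in $L^2$ through an adjoint problem is that of \cite{Hoff06,DM23}. The bound of an $H^{-1}$ distance by the distance of two flows goes back to Loeper \cite{Loe}, and maximal functions are used along flows as in Crippa--De Lellis \cite{CDL}.

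Section \ref{sec2} collects standard facts. Section \ref{sec3} contains the estimates for the linear problem and its adjoint, from which the regularity of weak solutions is deduced. The theorems are proved in Section \ref{sec4}.

We may suppose that $K\geq\tilde\rho$, that $P$ and $\nu$ are constant on $[K,\infty)$, and that $P(\tilde\rho)=0$. Then
$$
a=1/\nu,\qquad b=P/\nu
$$
are bounded Lipschitz functions, $\inf a>0$, and $b(\rho)$ is bounded in $L^2\cap L^\infty$. With $\cS=\mu(\Delta-\nabla\dv)$, equation (\ref{1.2}) becomes
\begin{equation}\label{1.6}
(\rho u)_t+\dv(\rho u\otimes u)=\cS u+\nabla F,\qquad\dv u=a(\rho)F+b(\rho).
\end{equation}
We use the convention $\dv(w\otimes u)=\partial_j(wu_j)$, and note that $-\int\cS v\cdot w\,dx=\mu\int\curl v\cdot\curl w\,dx$. The letter $C$ denotes constants depending only on the quantities listed in Theorem \ref{thm1} and on the Lebesgue exponents involved.

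\section{Preliminaries}\label{sec2}

Throughout, $p\in(N,4]$ and $p^*=2p/(p-2)$. Since $H^1\subset L^{p^*}$, the Sobolev inequalities give
\begin{equation}\label{2.1}
\begin{gathered}
\|fg\|_2\leq C\|f\|_p\|g\|_{H^1},\qquad\|f\|_\infty\leq C(\|f\|_2+\|\nabla f\|_p),\\
\|fg\|_{H^1}\leq C(\|f\|_2+\|\nabla f\|_p)\|g\|_{H^1}.
\end{gathered}
\end{equation}
The Hardy--Littlewood maximal operator $\cM$ is bounded on $L^l$ for $l>1$. For $f\in H^1$ and all $x,x'$ outside a null set (see \cite{CDL}),
\begin{equation}\label{2.2}
|f(x)-f(x')|\leq C|x-x'|\big(\cM\nabla f(x)+\cM\nabla f(x')\big).
\end{equation}

\begin{lemma}\label{lem2.1}
Let $0\leq\varrho\leq K$. Suppose that $\int\varrho\,dx\geq1/K$ if $\Omega=\T^N$, and that $\|\varrho-\tilde\rho\|_2\leq K$ if $\Omega=\R^N$. Then
$$
\|v\|_{H^1}\leq C(\|\sqrt\varrho v\|_2+\|\nabla v\|_2)\qquad\text{for all }v\in H^1.
$$
\end{lemma}

\begin{proof}
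On $\T^N$, the mean $\bar v$ satisfies $|\bar v|\int\varrho\leq\int\varrho|v|+\int\varrho|v-\bar v|$, and Poincar\'e's inequality applies. On $\R^N$, use $\tilde\rho\|v\|_2^2\leq\|\sqrt\varrho v\|_2^2+K\|v\|_4^2$, the bound $\|v\|_4^2\leq C\|v\|_2^{2-N/2}\|\nabla v\|_2^{N/2}$, and Young's inequality.
\end{proof}

The next lemma expresses the boundedness of the Riesz transforms.

\begin{lemma}\label{lem2.2}
Let $v\in H^1$.

(i) If $\dv v=f_1+f_2$ with $f_1,f_2\in L^2$, then $\nabla v=A_1+A_2$, where for all $1<l<\infty$
$$
\|A_1\|_l\leq C(\|f_1\|_l+\|\curl v\|_l),\qquad\|A_2\|_l\leq C\|f_2\|_l.
$$

(ii) If $\cS v+\nabla G=f$ with $G,f\in L^2$, then $\|\nabla G\|_l+\|\nabla\curl v\|_l\leq C\|f\|_l$ for $1<l<\infty$.
\end{lemma}

Let $j_\ep$ be a standard mollifier in $x$. We write $f^\ep=f*j_\ep$ and $D_\ep=\partial_t+u^\ep\cdot\nabla$.

\begin{lemma}[See \cite{DL}]\label{lem2.3}
Let $u\in L^2(0,T;H^1)$.

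(i) A bounded solution $\rho\geq0$ of (\ref{1.1}) with datum $\rho_0$ belongs to $C([0,T];L^1_{loc})$, and $\rho(0)=\rho_0$. If $\Phi$ is Lipschitz, or if $\Phi(\rho)=\sqrt\rho$, then
$$
\Phi(\rho)_t+\dv(\Phi(\rho)u)=c_\Phi\dv u,
$$
where the function $c_\Phi$ is bounded in terms of $\Phi$ and $\sup\rho$. For the square root, $c_\Phi=\sqrt\rho/2$.

(ii) If $f_t+\dv(fu)=g$ and $1/l=1/l_1+1/l_2\leq1$, then
$$
\|D_\ep f^\ep\|_l\leq\|g\|_l+C\|f\|_{l_1}\|\nabla u\|_{l_2}.
$$
If $f$ is bounded and $g\in L^2(0,T;L^2)$, then $D_\ep f^\ep\to g-f\dv u$ in $L^2(0,T;L^2_{loc})$.
\end{lemma}

\begin{proof}
For smooth $\Phi$, (i) is the renormalization theorem of \cite{DL}, with $c_\Phi=\Phi(\rho)-\rho\Phi'(\rho)$. The other cases follow by approximating $\Phi$. For (ii), write
$$
D_\ep f^\ep(x)=g^\ep(x)+\int f(x-z)\big(u^\ep(x)-u(x-z)\big)\cdot\nabla j_\ep(z)\,dz,
$$
and use $\|u^\ep-u(\cdot-z)\|_{l_2}\leq2\ep\|\nabla u\|_{l_2}$ for $|z|\leq\ep$. For fixed bounded $f$, the integral tends to $-f\dv u$ when $u$ is smooth, by Taylor's formula. By the uniform bound and density, it does so for every $u\in L^2(0,T;H^1)$.
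\end{proof}

We also recall the classical properties of log-Lipschitz flows. Let
$$
\omega(z)=z\log(e+1/z),
$$
which is an increasing function of $z>0$.

\begin{lemma}[See \cite{BCD,DL}]\label{lem2.4}
Let $u\in L^2(0,T;H^1)$ satisfy $\|u\|_2+\|\dv u\|_\infty+\|\curl u\|_\infty\leq h(t)$ with $h\in L^1(0,T)$. Then
$$
|u(x,t)-u(x',t)|\leq Ch(t)\,\omega(|x-x'|),
$$
and the problem $X_t=u(X,t)$, $X(y,0)=y$, defines a unique flow of homeomorphisms. Put $\sigma(y,t)=-\int_0^t\dv u(X(y,s),s)\,ds$. Then $|\sigma|\leq\|h\|_{L^1}$, and
$$
\int f(X(y,t))e^{-\sigma(y,t)}dy=\int f(x)\,dx\qquad\text{for }f\in L^1.
$$
The bounded solution of (\ref{1.1}) with datum $\rho_0$ satisfies $\rho(X(y,t),t)=\rho_0(y)e^{\sigma(y,t)}$.
\end{lemma}

On the torus we lift the flows to $\R^N$, so that the difference of two flows is a periodic function.

\section{A priori estimates}\label{sec3}

In this section $(\rho,u)$ is a weak solution of class $\cW_\kappa$, bounded by $K$. We treat it as a set of given coefficients and regularize it. For $\ep,\eta\in(0,1]$ put
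$$
\rho_\ep=\big((\sqrt\rho)^\ep\big)^2+\eta,\qquad a_\ep=a(\rho)^\ep,\qquad e_\ep=\partial_t\rho_\ep+\dv(\rho_\ep u^\ep),
$$
$$
k_\ep=|\nabla u^\ep|+|D_\ep(\sqrt\rho)^\ep|+|D_\ep a(\rho)^\ep|+|D_\ep b(\rho)^\ep|.
$$
Since $e_\ep=2(\sqrt\rho)^\ep D_\ep(\sqrt\rho)^\ep+\rho_\ep\dv u^\ep$, Lemma \ref{lem2.3} gives
\begin{equation}\label{3.1}
\|k_\ep\|_l\leq C\|\nabla u\|_l,\qquad|e_\ep|\leq C\sqrt{\rho_\ep}\,k_\ep,\qquad e_\ep\to0\ \text{ in }L^2(0,T;L^2_{loc})
\end{equation}
as $\ep,\eta\to0$. The factor $\sqrt{\rho_\ep}$ here is the reason for mollifying $\sqrt\rho$ rather than $\rho$. The inequality of Lemma \ref{lem2.1} holds with the weight $\rho_\ep$, uniformly in $\ep$ and $\eta$. Indeed, on $\T^N$ we have $\int\rho_\ep\geq(\int\sqrt\rho)^2\geq K^{-3}$, and on $\R^N$ the function $((\sqrt\rho)^\ep)^2-\tilde\rho$ is bounded in $L^2$.

On an interval $I=(t_0,t_1)\subset(0,T)$ consider the linear system
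\begin{equation}\label{3.2}
\rho_\ep D_\ep v=\cS v+\nabla G+\sqrt{\rho_\ep}\,g,\qquad\dv v=a_\ep G+\Pi,
\end{equation}
where $v(t_0)\in H^k$, $g\in L^2(I;H^k)$ and $\Pi\in H^1(I;H^k)$ for every $k$. After eliminating $G$, this is a uniformly parabolic system with coefficients smooth in $x$. It has a unique solution, which belongs to $H^1(I;H^k)$ for every $k$. By the equation, so does $D_\ep v$. This justifies the computations below.

\begin{lemma}\label{lem3.1}
Let $v$ solve (\ref{3.2}) and put $V=(G,\curl v)$. Then
\begin{align*}
&\sup_I\big(\|v\|_{H^1}^2+\|V\|_2^2\big)+\int_I\big(\|\sqrt{\rho_\ep}D_\ep v\|_2^2+\|V\|_{H^1}^2\big)dt\\
&\quad\leq C\|v(t_0)\|_{H^1}^2+C\sup_I\|\Pi\|_2^2+C\int_I\big(\|g\|_2^2+\|\nabla u\|_2^2\|\Pi\|_p^2+\|D_\ep\Pi\|_{H^{-1}}^2\big)dt,
\end{align*}
with $C$ independent of $\ep$, $\eta$ and $I$. The same holds for the backward problem, in which $D_\ep v$ is replaced by $-D_\ep v$ and $v(t_0)$ by $v(t_1)$.
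\end{lemma}

\begin{proof}
Write $\dot v=D_\ep v$ and $B=\|\sqrt{\rho_\ep}\dot v\|_2$. By Lemma \ref{lem2.2}(ii),
\begin{equation}\label{3.3}
\|V\|_{H^1}\leq C(\|V\|_2+B+\|g\|_2).
\end{equation}
Testing (\ref{3.2}) with $\dot v$ gives
$$
B^2+\int(\mu\curl v\cdot\curl\dot v+G\dv\dot v)\,dx=\int\sqrt{\rho_\ep}\,g\cdot\dot v\,dx.
$$
We have $\partial_j\dot v=D_\ep\partial_jv+\partial_ju^\ep\cdot\nabla v$ and
$$
GD_\ep\dv v=\tfrac12D_\ep(a_\ep G^2)+\tfrac12G^2D_\ep a_\ep+GD_\ep\Pi.
$$
Hence $W=\frac12\int(\mu|\curl v|^2+a_\ep G^2)dx$, which is comparable to $\|V\|_2^2$, satisfies
$$
W'+B^2\leq B\|g\|_2+C\int k_\ep|V|(|V|+|\nabla v|)\,dx+\|G\|_{H^1}\|D_\ep\Pi\|_{H^{-1}}.
$$
Split $\nabla v$ by Lemma \ref{lem2.2}(i), with $f_1=a_\ep G$ and $f_2=\Pi$. By (\ref{2.1}) and (\ref{3.1}),
\begin{align*}
\int k_\ep|V|(|V|+|\nabla v|)\,dx&\leq C\|\nabla u\|_2\big(\|V\|_4^2+\|V\|_{H^1}\|\Pi\|_p\big)\\
&\leq C\|\nabla u\|_2\big(\|V\|_2^{2-N/2}\|V\|_{H^1}^{N/2}+\|V\|_{H^1}\|\Pi\|_p\big).
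\end{align*}
Since $\kappa=4/(4-N)$, Young's inequality and (\ref{3.3}) yield
\begin{align*}
W'+C^{-1}(B^2+\|V\|_{H^1}^2)\leq{}&C(1+\|\nabla u\|_2^\kappa)W\\
&+C\big(\|g\|_2^2+\|\nabla u\|_2^2\|\Pi\|_p^2+\|D_\ep\Pi\|_{H^{-1}}^2\big).
\end{align*}
Gronwall's inequality gives the bounds on $V$ and $B$, and hence on $\|\nabla v\|_2\leq C(\|V\|_2+\|\Pi\|_2)$. Finally,
$$
\frac d{dt}\|\sqrt{\rho_\ep}v\|_2^2=\int(2\rho_\ep\dot v\cdot v+e_\ep|v|^2)\,dx\leq B^2+C(1+\|\nabla u\|_2)\|v\|_{H^1}^2,
$$
so Lemma \ref{lem2.1} and Gronwall's inequality bound $\|v\|_{H^1}$. The backward case follows by reversing time and the sign of $u$.
\end{proof}

The following duality estimate is the central lemma. It controls both the velocity $w$ and the pairing of the flux $E$ with solutions of the continuity equation.

\begin{lemma}\label{lem3.2}
Suppose that $w\in L^2(I;H^1)$, $E,f\in L^2(I;L^2)$ and $m\in L^2$ satisfy, in the weak sense,
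\begin{equation}\label{3.4}
(\rho w)_t+\dv(\rho w\otimes u)=\cS w+\nabla E+f,\qquad\rho w|_{t=t_0}=m.
\end{equation}
Let $g\in L^2(I;L^2)$ and $\Pi\in L^\infty(I;L^2\cap L^p)$ satisfy $\Pi_t+\dv(\Pi u)=0$ and
\begin{equation}\label{3.5}
\sup_I\|\Pi\|_2^2+\int_I\big(\|g\|_2^2+\|\nabla u\|_2^2\|\Pi\|_p^2\big)dt\leq L^2.
\end{equation}
Then there are $\varphi$ and $G$ with $\dv\varphi=a(\rho)G+\Pi$ such that
\begin{equation}\label{3.6}
\|\varphi\|_{L^\infty(I;H^1)}+\|(G,\curl\varphi)\|_{L^\infty(I;L^2)\cap L^2(I;H^1)}\leq CL
\end{equation}
and
\begin{equation}\label{3.7}
\begin{split}
\int_I\!\int(\sqrt\rho\,w\cdot g+E\Pi)\,dxdt\leq{}&CL\|m\|_{H^{-1}}\\
&+\int_I\!\int\big(f\cdot\varphi+(\dv w-a(\rho)E)G\big)dxdt.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Choose
$$
\eta=\ep+\big\|\big(\rho-((\sqrt\rho)^\ep)^2\big)w\big\|_{L^2(I;L^2)}.
$$
By dominated convergence $\eta\to0$ as $\ep\to0$. Since $\rho_\ep\geq\eta$,
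\begin{equation}\label{3.8}
\big\|\rho_\ep^{-1/2}(\rho-\rho_\ep)w\big\|_{L^2(I;L^2)}\leq\sqrt\eta\,\big(1+\|w\|_{L^2(I;L^2)}\big)\to0.
\end{equation}
Let $\varphi_\ep$ solve
\begin{equation}\label{3.9}
-\rho_\ep D_\ep\varphi_\ep=\cS\varphi_\ep+\nabla G_\ep+\sqrt{\rho_\ep}\,g^\ep,\qquad\dv\varphi_\ep=a_\ep G_\ep+\Pi^\ep,\qquad\varphi_\ep(t_1)=0.
\end{equation}
If $1/l=1/2+1/p$, then $l$ is conjugate to $p^*$, so that $L^l\subset H^{-1}$. Lemma \ref{lem2.3}(ii) therefore gives
$$
\|D_\ep\Pi^\ep\|_{H^{-1}}\leq C\|\nabla u\|_2\|\Pi\|_p.
$$
By Lemma \ref{lem3.1}, $(\varphi_\ep,G_\ep)$ satisfies (\ref{3.6}), and $\sqrt{\rho_\ep}D_\ep\varphi_\ep$ is bounded in $L^2(I;L^2)$. Let $(\varphi,G)$ be a weak limit along a sequence $\ep\to0$. It satisfies (\ref{3.6}) and $\dv\varphi=a(\rho)G+\Pi$.

By density, $\varphi_\ep$ is an admissible test function in (\ref{3.4}). We also test (\ref{3.9}) with $w$. This gives
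\begin{align*}
\iint\big(-\rho w\cdot(\partial_t+u\cdot\nabla)\varphi_\ep+\mu\curl w\cdot\curl\varphi_\ep+E\dv\varphi_\ep\big)&=\int m\cdot\varphi_\ep(t_0)+\iint f\cdot\varphi_\ep,\\
\iint\big(-\rho_\ep w\cdot D_\ep\varphi_\ep+\mu\curl w\cdot\curl\varphi_\ep+G_\ep\dv w\big)&=\iint\sqrt{\rho_\ep}\,w\cdot g^\ep.
\end{align*}
Subtracting, and inserting the value of $\dv\varphi_\ep$, we obtain
\begin{align*}
\iint(\sqrt{\rho_\ep}\,w\cdot g^\ep+E\Pi^\ep)={}&\int m\cdot\varphi_\ep(t_0)+\iint\big(f\cdot\varphi_\ep+(\dv w-a_\ep E)G_\ep\big)\\
&+\iint(\rho-\rho_\ep)w\cdot D_\ep\varphi_\ep+\iint\rho w\cdot\big((u-u^\ep)\cdot\nabla\big)\varphi_\ep.
\end{align*}
The first integral on the last line tends to zero by (\ref{3.8}). The second is at most
$$
CL\|w\|_{L^2(I;L^4)}\|u-u^\ep\|_{L^2(I;L^4)},
$$
which also tends to zero. Since $a_\ep E\to a(\rho)E$ strongly in $L^2(I;L^2)$, we can pass to the limit in the other space-time integrals, and (\ref{3.7}) follows.
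\end{proof}

We can now show that weak solutions satisfy Hoff's estimates. From here on, $V_u=(F,\curl u)$ and $\dot u=u_t+u\cdot\nabla u$.

\begin{lemma}\label{lem3.3}
Let $\tau\in[0,T)$. Suppose that $(\rho,u)$ is a weak solution on $[\tau,T]$ with data $(\rho(\tau),\rho(\tau)u_\tau)$, where $u_\tau\in H^1$, and put $Y=1+\|u_\tau\|_{H^1}$. Then
\begin{equation}\label{3.10}
\operatorname*{ess\,sup}_{\tau<t<T}\|u\|_{H^1}^2+\int_\tau^T\|V_u\|_{H^1}^2dt\leq CY^2.
\end{equation}
If moreover $\nabla u\in L^2(0,T;L^p)$, then $\rho\dot u=\cS u+\nabla F$ on $(\tau,T)$ and
\begin{equation}\label{3.11}
\operatorname*{ess\,sup}_{\tau<t<T}\,(t-\tau)\|\sqrt\rho\dot u\|_2^2+\int_\tau^T(t-\tau)\|\dot u\|_{H^1}^2dt\leq CY^2,
\end{equation}
where $C$ now depends also on $\|\nabla u\|_{L^2(0,T;L^p)}$.
\end{lemma}

\begin{proof}
Take $\eta=\ep$. Let $v_\ep$ solve (\ref{3.2}) on $(\tau,T)$ with $g=0$, $\Pi=b(\rho)^\ep$ and $v_\ep(\tau)=u_\tau^\ep$. We have $\|\Pi\|_2+\|\Pi\|_\infty\leq C$ and $\|D_\ep\Pi\|_2\leq C\|\nabla u\|_2$, so the right-hand side in Lemma \ref{lem3.1} is at most $CY^2$. Let $v$ be a weak limit of $v_\ep$. Since
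$$
\rho_\ep D_\ep v_\ep=(\rho_\ep v_\ep)_t+\dv(\rho_\ep v_\ep\otimes u^\ep)-e_\ep v_\ep,
$$
it follows from (\ref{3.1}) that
$$
(\rho v)_t+\dv(\rho v\otimes u)=\cS v+\nabla\big(\nu(\rho)\dv v-P(\rho)\big),\qquad\rho v|_{t=\tau}=\rho(\tau)u_\tau.
$$
Thus $w=u-v$ solves (\ref{3.4}) with $E=\nu(\rho)\dv w$, $f=0$ and $m=0$. Lemma \ref{lem3.2}, with $g=\sqrt\rho w$ and $\Pi=0$, gives $\sqrt\rho w=0$. The equation then reduces to
\begin{equation}\label{3.12}
\cS w+\nabla(\nu(\rho)\dv w)=0.
\end{equation}
Testing with $w$ gives $\nabla w=0$, and so $w=0$ by Lemma \ref{lem2.1}. Hence $v=u$, and (\ref{3.10}) follows by lower semicontinuity.

To prove (\ref{3.11}) we return to $v_\ep$, which we now denote by $v$, and use the notation of Lemma \ref{lem3.1}. The equation reads $\rho_\ep\dot v_i=\partial_jS_{ij}$, where
$$
S_{ij}=\mu\partial_jv_i+\big(a_\ep^{-1}(\dv v-\Pi)-\mu\dv v\big)\delta_{ij}.
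$$
Applying the operator $\partial_t+\dv(u^\ep\,\cdot)$ we get
$$
\rho_\ep D_\ep\dot v_i+e_\ep\dot v_i=\partial_j\big(D_\ep S_{ij}+S_{ij}\dv u^\ep-S_{ik}\partial_ku_j^\ep\big).
$$
After commuting $D_\ep$ with the derivatives of $v$, this becomes
$$
\rho_\ep D_\ep\dot v+e_\ep\dot v=\cS\dot v+\nabla(a_\ep^{-1}\dv\dot v)+\dv\Xi,\qquad|\Xi|\leq Ck_\ep(|\nabla v|+1).
$$
Testing with $\dot v$ yields
$$
\frac12(B^2)'+C^{-1}\|\nabla\dot v\|_2^2\leq\frac12\int|e_\ep||\dot v|^2dx+\|\Xi\|_2\|\nabla\dot v\|_2.
$$
By (\ref{3.1}) and (\ref{2.1}), the integral is at most $CB\|\nabla u\|_p\|\dot v\|_{H^1}$. By Lemma \ref{lem2.2} and (\ref{3.3}), $\|\nabla v\|_{p^*}\leq C(\|V\|_{H^1}+1)\leq C(B+Y)$, and therefore
$$
\|\Xi\|_2\leq C\|\nabla u\|_p(B+Y)+C\|\nabla u\|_2.
$$
Applying Lemma \ref{lem2.1} to $\dot v$, we arrive at
$$
(B^2)'+C^{-1}\|\dot v\|_{H^1}^2\leq C\big(1+\|\nabla u\|_2^2+\|\nabla u\|_p^2\big)(B^2+Y^2).
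$$
Multiply by $t-\tau$, recall that $\int_\tau^TB^2dt\leq CY^2$, and use Gronwall's inequality. This gives (\ref{3.11}) with $\rho_\ep$ and $D_\ep v_\ep$ in place of $\rho$ and $\dot u$. Since $D_\ep v_\ep\to\dot u$ in the sense of distributions, the remaining assertions follow as $\ep\to0$.
\end{proof}

Now let $q>\kappa$. This is equivalent to $N/2-1<1-2/q$, so we can fix $\theta$, and then $p\in(N,4]$ close to $N$, such that
\begin{equation}\label{3.13}
N\Big(\frac12-\frac1p\Big)<\theta<1-\frac2q.\qquad\text{We put}\quad\delta=\frac1q+\frac\theta2<\frac12.
\end{equation}
Define $\bar p$ by $1/p=(1-\theta)/2+\theta/\bar p$. Then $0<1/2-1/\bar p<1/N$, so $H^1\subset L^{\bar p}$. By H\"older's and Young's inequalities,
\begin{equation}\label{3.14}
t^{\theta/2}\|f\|_p\leq\|f\|_2^{1-\theta}\big(\sqrt t\,\|f\|_{\bar p}\big)^\theta\leq\|f\|_2+\sqrt t\,\|f\|_{\bar p}.
\end{equation}

\begin{proposition}\label{prop}
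Let $(\rho,u)$ be a weak solution of class $\cW_q$, $q>\kappa$, bounded by $K$. Then $\rho\dot u=\cS u+\nabla F$, $u_t\in L^2(\tau,T;L^2)$ for each $\tau>0$, and
\begin{equation}\label{3.15}
\|u(t)\|_{H^1}\leq Ct^{-1/q},\qquad\|\nabla u(t)\|_p\leq Ct^{-\delta}\qquad(0<t\leq T).
\end{equation}
The function $h(t)=1+\|u\|_{H^1}+\|\nabla V_u\|_p+t^{(1-\theta)/2}\|\dot u\|_{H^1}$ satisfies
\begin{equation}\label{3.16}
\int_0^T\big(h\log(e+1/t)+th^2\big)dt\leq C,\qquad\|V_u\|_\infty+\|\dv u\|_\infty\leq Ch.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{1.6}),
\begin{equation}\label{3.17}
\|(\rho u)_t\|_{H^{-1}}\leq C(1+\|u\|_{H^1}^2).
\end{equation}
So the momentum is continuous in $H^{-1}$, and Lemma \ref{lem3.3} applies with $u_\tau=u(\tau)$ for almost every $\tau$. Given $t\in(0,T]$, choose such a $\tau\in(t/8,t/4)$ with $Y\leq Ct^{-1/q}$. Then (\ref{3.10}) gives the first bound in (\ref{3.15}) almost everywhere. By Lemma \ref{lem2.2}(i) and (\ref{3.14}),
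\begin{equation}\label{3.18}
\|\nabla u(s)\|_p\leq C+Cs^{-\theta/2}\big(\|V_u\|_2+\sqrt s\,\|V_u\|_{H^1}\big).
\end{equation}
Hence $\int_{t/2}^t\|\nabla u\|_p^2ds\leq Ct^{1-2\delta}$. Summing over dyadic intervals gives $\|\nabla u\|_{L^2(0,T;L^p)}\leq C$.

The second part of Lemma \ref{lem3.3} is now available. With the same choice of $\tau$ it gives
\begin{equation}\label{3.19}
\|\sqrt\rho\dot u(t)\|_2\leq Ct^{-1/2-1/q}\ \text{ a.e.},\qquad\int_{t/2}^t\|\dot u\|_{H^1}^2ds\leq Ct^{-1-2/q}.
\end{equation}
As $\|\nabla V_u\|_2\leq C\|\sqrt\rho\dot u\|_2$, the second bound in (\ref{3.15}) follows almost everywhere from (\ref{3.18}). By (\ref{2.1}), $u_t=\dot u-u\cdot\nabla u$ is square integrable away from $t=0$. Thus $u\in C((0,T];L^2)$, and (\ref{3.15}) holds for every $t$.

Finally, Lemma \ref{lem2.2}(ii) and (\ref{3.14}) give
$$
\|\nabla V_u\|_p\leq C\|\rho\dot u\|_p\leq Ct^{-\theta/2}\big(\|\sqrt\rho\dot u\|_2+\sqrt t\,\|\dot u\|_{H^1}\big).
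$$
So (\ref{3.19}) implies $\int_{t/2}^th^2ds\leq Ct^{-2\delta}$, whence
$$
\int_{t/2}^th\,ds\leq Ct^{1/2-\delta},\qquad\int_{t/2}^tsh^2ds\leq Ct^{1-2\delta}.
$$
Since $\delta<1/2$, dyadic summation proves the first part of (\ref{3.16}). The second part follows from (\ref{2.1}) and (\ref{1.6}).
\end{proof}

\section{Proof of the main theorems}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm1}]
It suffices to prove (\ref{1.5}) for $\ep>0$. We first fix the notation and then proceed in six steps.

By Proposition \ref{prop}, Lemma \ref{lem2.4} applies to both solutions. Let $X_i$ and $\sigma_i$ be as in that lemma. Then $|\sigma_i|\leq C$, and composition with $X_i(\cdot,t)$ is bounded on every $L^l$. Let $F_i$ be the effective fluxes, and let $h$ be the function of Proposition \ref{prop} for the second solution. We write
$$
r_i=\rho_{0i},\qquad w=u_1-u_2,\qquad E=F_1-F_2,\qquad z=\sigma_1-\sigma_2,\qquad[\Phi]=\Phi(\rho_1)-\Phi(\rho_2).
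$$
For $t>0$ define a norm and its dual by
$$
\|\chi\|_{(t)}=\|\chi\|_2+t^{\theta/2}\|\chi\|_p,\qquad\|f\|_{(t)}^*=\sup\Big\{\int|f\chi|\,dy:\ \|\chi\|_{(t)}\leq1\Big\}.
$$
The dual norm is monotone in $|f|$, is nonincreasing in $t$, and does not exceed $\|f\|_2$. Put
$$
U(t)=\|\sqrt{\rho_1}w(t)\|_2,\qquad\xi(t)=\|\sqrt{r_1}(X_1-X_2)(t)\|_2,\qquad\zeta(t)=\|r_1z(t)\|_{(t)}^*,
$$
and, with $\ep_1=\ep^{1/2-1/q}$,
$$
Z(t)=\ep_1+\|U\|_{L^2(0,t)}+\sup_{0<s\leq t}\Big(\frac{\xi(s)}{\sqrt s}+\zeta(s)\Big).
$$
By (\ref{3.15}) we have $\xi(s)+\|z(s)\|_2\leq Cs^{1-1/q}$. So $Z$ is finite and nondecreasing.

\medskip
\emph{Step 1. Functions of the density.} We claim that for Lipschitz $\Phi$ and $f\in H^1$,
\begin{align}
\Big|\int[\Phi](t)f\,dx\Big|&\leq C\operatorname{Lip}(\Phi)\Big((\xi(t)+\ep)\|f\|_{H^1}+\zeta(t)\|f\|_{(t)}\Big),\label{4.1}\\
\Big|\int(\rho_1-\rho_2)(t)f\,dx\Big|&\leq C(\xi(t)+\ep)\|f\|_{H^1}.\label{4.2}
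\end{align}
We may assume that $\Phi(0)=0$, $\operatorname{Lip}(\Phi)\leq1$ and $f\in C_c^\infty$. Let $Q_i=e^{-\sigma_i}\Phi(r_ie^{\sigma_i})$. By Lemma \ref{lem2.4},
$$
\int[\Phi]f\,dx=\int Q_1\big(f(X_1)-f(X_2)\big)dy+\int(Q_1-Q_2)f(X_2)\,dy.
$$
Since $|Q_1|\leq r_1$, inequality (\ref{2.2}) bounds the first integral by $C\xi\|\nabla f\|_2$. Since
$$
|Q_1-Q_2|\leq C(r_1|z|+|r_1-r_2|),
$$
the second is bounded by $C\zeta\|f\|_{(t)}+C\ep\|f\|_2$. This proves (\ref{4.1}). For $\Phi(\rho)=\rho$ we have $Q_i=r_i$, and (\ref{4.2}) follows.

\medskip
\emph{Step 2. The positions of the particles.} We have
$$
\partial_t(X_1-X_2)=w(X_1)+u_2(X_1)-u_2(X_2),\qquad\|\sqrt{r_1}\,w(X_1)\|_2=U.
$$
Let $d>0$. We use the log-Lipschitz bound where $|X_1-X_2|\geq d$, and (\ref{2.2}) elsewhere. This gives
$$
\big\|\sqrt{r_1}\big(u_2(X_1)-u_2(X_2)\big)\big\|_2\leq Ch\,\xi\log(e+1/d)+Cd\|\nabla u_2\|_2.
$$
At time $s$ take $d=\sqrt s\,Z(s)\geq\xi(s)$. The right-hand side is then at most $C\sqrt s\,h\log(e+1/s)\,\omega(Z)$. Integrating in time, we obtain
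\begin{equation}\label{4.3}
\frac{\xi(t)}{\sqrt t}\leq\|U\|_{L^2(0,t)}+C\int_0^th\log(e+1/s)\,\omega(Z)\,ds.
\end{equation}

\medskip
\emph{Step 3. The compressions of the particles.} Let $\Theta(r,\sigma)=\int_0^\sigma\nu(re^\varsigma)\,d\varsigma$. Since $\partial_t\sigma_i=-\dv u_i(X_i)$ and $\nu(\rho_i)\dv u_i=F_i+P(\rho_i)$,
$$
\Theta(r_i,\sigma_i(t))=-\int_0^t\big(F_i(X_i,s)+P(r_ie^{\sigma_i})\big)ds.
$$
We have $\partial_\sigma\Theta\geq\inf\nu>0$, and $\Theta$ is Lipschitz in $r$ for bounded $\sigma$. Subtracting the two identities and multiplying by $r_1$, we find
$$
r_1|z(t)|\leq C\Big(|r_1-r_2|+|A(t)|+\int_0^t\big(r_1|z|+r_1|F_2(X_1)-F_2(X_2)|\big)ds\Big),
$$
where
$$
A(y,t)=\int_0^tE(X_1(y,s),s)\,ds.
$$
Let $s\leq t$ and $\|\chi\|_{(t)}\leq1$. By (\ref{2.2}) and Lemma \ref{lem2.2}(ii), at time $s$,
\begin{align*}
\int r_1|F_2(X_1)-F_2(X_2)||\chi|\,dy&\leq C\xi\|\nabla F_2\|_{p^*}\|\chi\|_p\\
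&\leq C\sqrt s\,Z\,\|\dot u_2\|_{H^1}s^{-\theta/2}\leq ChZ.
\end{align*}
Also $\|r_1z(s)\|_{(t)}^*\leq\zeta(s)\leq h(s)Z(s)$. Therefore
\begin{equation}\label{4.4}
\zeta(t)\leq C\ep+C\|A(t)\|_{(t)}^*+C\int_0^thZ\,ds.
\end{equation}

\medskip
\emph{Step 4. The velocity and the integrated flux.} We show that, for every $\tau\in(0,1)$ and with $C$ independent of $\tau$,
\begin{equation}\label{4.5}
\begin{split}
\|U\|_{L^2(0,t)}+\|A(t)\|_{(t)}^*\leq{}&C\ep_1+C\tau^{1/2-\delta}Z(t)\\
&+C\int_0^t(\tau^{-1}+h)Z\,ds+C\Big(\int_0^tsh^2Z^2ds\Big)^{1/2}.
\end{split}
\end{equation}
For $t\leq\ep$, (\ref{3.15}) gives directly
\begin{equation}\label{4.6}
\|U\|_{L^2(0,t)}+\|A(t)\|_2\leq C\ep_1.
\end{equation}
So let $t>\ep$ and $I=(\ep,t)$.

Since $u_2\in H^1(\Omega\times I)$, the continuity equation for $\rho_1$ implies
$$
(\rho_1u_2)_t+\dv(\rho_1u_2\otimes u_1)=\rho_1\dot u_2+\rho_1w\cdot\nabla u_2.
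$$
We subtract this from (\ref{1.6}) for the first solution and use $\rho_2\dot u_2=\cS u_2+\nabla F_2$. It follows that $w$ and $E$ solve (\ref{3.4}) on $I$, with coefficients $(\rho_1,u_1)$ and
$$
f=-(\rho_1-\rho_2)\dot u_2-\rho_1w\cdot\nabla u_2\in L^2(I;L^2),\qquad m=(\rho_1w)(\ep).
$$
The second equation in (\ref{1.6}) gives
\begin{equation}\label{4.7}
\dv w-a(\rho_1)E=[a]F_2+[b].
\end{equation}

To estimate $m$, write $m=(\rho_1u_1-\rho_2u_2)(\ep)-((\rho_1-\rho_2)u_2)(\ep)$. By (\ref{3.17}) and (\ref{3.15}), the first term has $H^{-1}$ norm at most $C\ep^{1-2/q}$. For the second, let $\|\psi\|_{H^1}\leq1$. Then $\|u_2(\ep)\cdot\psi\|_2+\|\nabla(u_2(\ep)\cdot\psi)\|_{3/2}\leq C\ep^{-1/q}$, and the continuity equations yield
$$
\Big|\int((\rho_1-\rho_2)u_2)(\ep)\cdot\psi\,dx\Big|\leq C\ep^{-1/q}\Big(\ep+\int_0^\ep\|\rho_1u_1-\rho_2u_2\|_3ds\Big)\leq C\ep^{1-2/q}.
$$
Thus $\|m\|_{H^{-1}}\leq C\ep_1$.

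Now take any $g$ and $\chi$ with $\|g\|_{L^2(I;L^2)}\leq1$ and $\|\chi\|_{(t)}\leq1$, and define $\Pi$ by
$$
\Pi(X_1(y,s),s)=\chi(y)e^{\sigma_1(y,s)}.
$$
By Lemma \ref{lem2.4}, $\int\Pi(s)\psi\,dx=\int\chi\,\psi(X_1(s))\,dy$ for $\psi\in L^2$. Hence $\Pi$ solves the continuity equation with velocity $u_1$, and
$$
\int_I\!\int E\Pi\,dxds=\int(A(t)-A(\ep))\chi\,dy.
$$
Moreover $\|\Pi\|_2\leq C$ and $\|\Pi\|_p\leq Ct^{-\theta/2}$. By (\ref{3.13}),
$$
\int_I\|\nabla u_1\|_2^2\|\Pi\|_p^2ds\leq Ct^{1-2/q-\theta}\leq C.
$$
So (\ref{3.5}) holds with $L=C$. Lemma \ref{lem3.2} and (\ref{4.7}) give
\begin{equation}\label{4.8}
\int_I\!\int\sqrt{\rho_1}w\cdot g\,dxds+\int(A(t)-A(\ep))\chi\,dy\leq C\ep_1+\int_I(I_1+I_2+I_3)\,ds,
\end{equation}
where
\begin{gather*}
I_1=\Big|\int(\rho_1-\rho_2)\dot u_2\cdot\varphi\,dx\Big|,\qquad I_2=\Big|\int([a]F_2+[b])G\,dx\Big|,\\
I_3=\Big|\int\rho_1(w\cdot\nabla u_2)\cdot\varphi\,dx\Big|.
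\end{gather*}

Let $J(s)=\|(G,\curl\varphi)(s)\|_{H^1}$, so that $\|J\|_{L^2(I)}\leq C$. By (\ref{3.6}), (\ref{3.14}) and Lemma \ref{lem2.2}(i), for $s\in I$,
$$
\|G\|_{(s)}+s^{\theta/2}(\|\varphi\|_2+\|\nabla\varphi\|_p)\leq C(1+\sqrt s\,J).
$$
Since $s\geq\ep$, we also have $\xi(s)+\ep\leq2\sqrt s\,Z(s)$. Hence (\ref{4.2}) and (\ref{2.1}) give
$$
I_1\leq C\sqrt s\,Z\,\|\dot u_2\|_{H^1}(\|\varphi\|_2+\|\nabla\varphi\|_p)\leq ChZ(1+\sqrt s\,J).
$$
By (\ref{2.1}) and (\ref{3.16}), $\|F_2G\|_{H^1}\leq ChJ$ and $\|F_2G\|_{(s)}\leq Ch\|G\|_{(s)}$. Applying (\ref{4.1}) with the test functions $F_2G$ and $G$, we get
$$
I_2\leq C\sqrt s\,ZhJ+CZh\|G\|_{(s)}\leq ChZ(1+\sqrt s\,J).
$$
Consequently
$$
\int_I(I_1+I_2)\,ds\leq C\int_0^thZ\,ds+C\Big(\int_0^tsh^2Z^2ds\Big)^{1/2}.
$$
Finally, $I_3\leq CU\|\nabla u_2\|_p\|\varphi\|_{H^1}\leq CUs^{-\delta}$. By the Cauchy--Schwarz inequality, the times $s>t-\tau$ contribute at most $C\tau^{1/2-\delta}Z(t)$ to $\int_II_3ds$. If $t>\tau$, the earlier times contribute at most
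$$
CZ(t-\tau)\leq C\tau^{-1}\int_0^tZ\,ds.
$$
We insert these bounds in (\ref{4.8}), take the supremum over $g$ and $\chi$, and add (\ref{4.6}) at time $\ep$. This proves (\ref{4.5}).

\medskip
\emph{Step 5. The logarithmic Gronwall argument.} We combine (\ref{4.3}), (\ref{4.4}) and (\ref{4.5}). Since the resulting bound is nondecreasing in $t$, and $Z\leq\omega(Z)$, we get
\begin{align*}
Z(t)\leq{}&C\ep_1+C\tau^{1/2-\delta}Z(t)+C\int_0^t\big(\tau^{-1}+h\log(e+1/s)\big)\omega(Z)\,ds\\
&+CZ(t)^{1/2}\Big(\int_0^tsh^2Z\,ds\Big)^{1/2}.
\end{align*}
Fix $\tau$ so small that $C\tau^{1/2-\delta}\leq1/4$, and apply Young's inequality to the last term. By (\ref{3.16}) there is $H\geq0$ with $\|H\|_{L^1(0,T)}\leq C$ such that
$$
Z(t)\leq R(t):=C\ep_1+\int_0^tH\,\omega(Z)\,ds.
$$
As $\omega$ is increasing, $R'\leq HR\log(e+1/R)$.

Divide $[0,T]$ into $n\leq2\|H\|_{L^1}+1$ intervals $[t_k,t_{k+1}]$, on each of which the integral of $H$ is at most $1/2$. On such an interval $R'\leq HR\log(e+1/R(t_k))$, because $R$ is nondecreasing. Gronwall's inequality gives
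$$
R(t_{k+1})\leq R(t_k)\Big(e+\frac1{R(t_k)}\Big)^{1/2}=\big(eR(t_k)^2+R(t_k)\big)^{1/2}.
$$
Starting from $R(0)=C\ep_1$ with $\ep_1\leq1$, we find by induction that $R(t_k)\leq C\ep_1^{2^{-k}}$. Hence $Z(T)\leq C\ep^\alpha$ for some $\alpha>0$ with the stated dependence. Since $\|f\|_{(t)}\leq C\|f\|_{H^1}$, estimate (\ref{1.5}) follows from (\ref{4.1}) and the definition of $Z$.

\medskip
\emph{Step 6. Uniqueness.} If the data coincide, then (\ref{1.5}) holds for every $\ep\in(0,1]$. So $\rho_1=\rho_2=:\rho$ and $\rho w=0$. The left-hand sides of the two momentum equations (\ref{1.6}) are then equal, and therefore $w$ solves (\ref{3.12}). As in Lemma \ref{lem3.3}, this gives $w=0$ almost everywhere, including on the vacuum set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first part of Lemma \ref{lem3.3}, with $\tau=0$ and $p=4$, shows that $u\in L^\infty(0,T;H^1)$. So every solution of class $\cW_\kappa$ with these data is of class $\cW_q$ for all $q$, and Theorem \ref{thm1} applies. For the last assertion, Lemma \ref{lem2.1} shows that the stated bounds imply $u\in L^2(0,T;H^1)$.
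\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Under these hypotheses, Huang and Li \cite[Theorem 1.2]{HL} construct a global weak solution. It is a limit of strong solutions which obey the energy inequality and, on each $[0,T]$, a uniform upper bound for the density. It is therefore of class $\cW_2$. The functions $\rho^\gamma$ and $\rho^\beta$ satisfy (\ref{1.4}), so uniqueness follows from Theorem \ref{thm2}.
\end{proof}

\end{document}
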